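\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{thrmA}{Theorem A}
\newtheorem*{thrmB}{Theorem B}
\newtheorem*{propC}{Proposition C}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\ld{\operatorname{ld}}
\newcommand\lc{\operatorname{lc}}
\newcommand\ct{\operatorname{ct}}
\newcommand\ord{\operatorname{ord}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\PSPACE{\mathsf{PSPACE}}
\newcommand\coNP{\mathsf{coNP}}

\begin{document}

\title{Degree bounds for integration in finite terms}
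\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit bound for the degree of an elementary antiderivative in a
transcendental tower of exponentials and logarithms defined
over~$\QQ(\sqrt{-1})$. The bound is polynomial in the degrees and coefficients
of the data and singly exponential in the height of the tower, and both
dependences are necessary. It turns the Risch--Norman heuristic into a decision
procedure for these towers, and it shows that their integration problem, proved
decidable by Risch in~1969, lies in~$\PSPACE$.
\end{abstract}

\maketitle

Liouville showed that some elementary functions, $e^{x^2}$ for instance, have no
elementary antiderivative. In~1969, R.\,Risch~\cite{Ris} proved that the
existence of such an antiderivative is decidable when the integrand lies in a
tower of algebraically independent exponentials and logarithms. His algorithm
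removes one generator at a time, and each stage calls the stage below many
times, on data produced by the earlier calls. This makes the size of the
computation hard to predict. We know of no published complexity bound for towers
of arbitrary height.

A second approach, known as the Risch--Norman or parallel method~\cite{NoM, Dav},
treats all generators at once. One guesses a denominator and a degree for the
antiderivative, and solves a linear system for its coefficients. The irreducible
factors that can occur in the denominator are understood~\cite{DaT, Bro2}.
However, some multiplicities and the degree of the numerator are chosen
heuristically, so a failure of the method proves nothing~\cite[Chap.~10]{Bro}.
The problem of finding explicit valid bounds was stated as open by
E.\,Kaltofen~\cite{Kal} in~1984. He attributed the difficulty to the cases of
Risch's analysis in which leading terms cancel, and he solved the base case,
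where only exponentials of rational functions occur.

In this paper we solve that problem for all towers with Gaussian rational
coefficients, a setting that also covers the trigonometric functions. Let
$z_1 = x$ and, for $2 \le j \le m$, let $z_j$ be the exponential or the logarithm
of a rational function $a_j/b_j$ of $z_1, \dots, z_{j-1}$. Assume that
$z_1, \dots, z_m$ are algebraically independent, and let $f = a_0/b_0$ be a
rational function of them. We say that these data have \emph{height}~$m$ and
\emph{size} at most~$S$, where $S \ge 2$ is an integer, if each of the
polynomials $a_j, b_j$ has degree at most~$S$ in every variable and has Gaussian
integer coefficients whose absolute values sum to at most~$S$. Put
$$Q = b_0 \, z_1 \cdots z_m \prod_{j=2}^m a_j b_j.$$

\begin{thrmA}
If $f$ has an elementary antiderivative, then it has one of the form
$$\frac PT + \sum_s c_s \log p_s,$$
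where the $c_s$ are constants, the $p_s$ are the irreducible factors of~$Q$
over~$\CC$, the polynomial~$T$ is a product of powers of the~$p_s$, and the
polynomials $P$ and~$T$ have degree at most~$S^{8m^3}$ in every variable.
\end{thrmA}

Integrability thus amounts to the solvability of one linear system that can be
written down in advance. We deduce

\begin{thrmB}
Whether $f$ has an elementary antiderivative can be decided in
time~$S^{O(m^4)}$. When the tower and the integrand are given by arithmetic
formulas with numbers in binary, the problem belongs to~$\PSPACE$.
\end{thrmB}

In the other direction, simple examples show that Theorem~A is optimal up to the
power of~$m$ in the exponent, and that a polynomial time algorithm is not to be
expected for binary inputs.

\begin{propC}
$(i)$ For $m = 2n+1 \ge 3$ and $S \ge m$, there is an integrable~$f$ of
height~$m$ and size at most~$S$ for which $T$ must have degree at least
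$\lfloor (S-1)/2 \rfloor^n$.

$(ii)$ For inputs given by formulas, the problem is $\coNP$-hard, even for
$m = 2$.
\end{propC}

The closest recent results that we know are the following. H.\,Du and
C.\,Raab~\cite{DuR} derive rigorous degree bounds from complete reduction
systems, in fields where such a system is available.
S.\,Blake~\cite{Bla1, Bla2, Bla3}, who also allows a radical, proves bounds in
the top variable and at places that satisfy certain criteria, the remaining
bounds being guessed. S.\,Chen \emph{et al.}~\cite{CDG} give a new decision
procedure, based on a complete reduction, for transcendental Liouvillian towers.

The local ingredients of our proof are classical. The difficulty lies in
combining them, because the equations met low in the tower depend on the
solutions found higher up, and estimates applied stage by stage compound. We
avoid this by expanding the antiderivative in all the higher variables at once.
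We show that, in the equation for the coefficient of a monomial~$z^\alpha$,
cancellation can occur only at an order that is at most linear in~$\alpha$. We
then attach to~$\alpha$ a rank, which is an affine function of~$\alpha$, and
bound the poles of all coefficients by induction on the rank. The estimates never
involve the numerical coefficients of an intermediate solution.

Section~\ref{S:Context} collects the facts about towers and their places that we
need. The bound on cancellation is proved in Section~\ref{S:Cancel}, and
Theorem~A in Section~\ref{S:Degree}. Section~\ref{S:Complexity} contains the
proofs of Theorem~B and Proposition~C. In Section~\ref{S:Extension}, we extend
the results to some special functions and list what remains open. An appendix
recalls the facts about space-bounded computation that are used.

\section{The differential context}
\label{S:Context}

The material of this section is essentially known. We include proofs because
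precise forms of the statements are needed later.

\subsection{Elementary towers}

Let $z_1, \dots, z_m$ be indeterminates. We put $K_j = \CC(z_1, \dots, z_j)$ and
$K = K_m$, and write $\partial_i$ for $\partial/\partial z_i$. The \emph{degree}
of a polynomial always means the largest of its degrees in the individual
variables.

\begin{defi}
A \emph{tower} of height~$m$ is a $\CC$-linear derivation~$D$ of~$K$ such that
$Dz_1 = 1$ and, for each $j \ge 2$, there is a nonzero $u_j = a_j/b_j$
in~$K_{j-1}$ with
$$Dz_j = z_j \, Du_j \qquad\text{or}\qquad Dz_j = Du_j/u_j.$$
The index~$j$ is called \emph{exponential} in the first case and
\emph{logarithmic} in the second. The index~$1$ and the logarithmic indices are
called \emph{primitive}. The tower is \emph{regular} if the kernel of~$D$
is~$\CC$.
\end{defi}

Algebraically independent functions, as in the introduction, define a regular
tower. From now on we fix a regular tower and an element~$f$ of~$K$, of size at
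most~$S$. We write $w^\dagger$ for $Dw/w$. Regularity gives, for $w$
in~$K_{j-1}$,
\begin{align}
\label{E:RegExp}
w^\dagger + k \, Du_j &\ne 0
&&\text{for $j$ exponential, $w \ne 0$ and $k \in \ZZ \setminus \{0\}$},\\
\label{E:RegPrim}
Dw &\ne Dz_j &&\text{for $j$ primitive},
\end{align}
since otherwise $w z_j^k$ or $z_j - w$ would be a new constant. To treat both
kinds of indices together, we put $(\lambda_j, \eps_j) = (u_j, z_j)$ for $j$
exponential and $(\lambda_j, \eps_j) = (z_j, u_j)$ for $j$ logarithmic. Then
$D\lambda_j = \eps_j^\dagger$ holds for $j \ge 2$. We also put $\lambda_1 = 1$.

\begin{lemm}
\label{L:Denom}
The polynomial $Q$ has degree at most $2mS$. For each~$i$, both $Q^2 Dz_i$ and
$Q^2 z_i^\dagger$ are polynomials of degree at most~$4mS$.
\end{lemm}

\begin{proof}
The first claim is clear. Put $q_1 = 1$ and $q_j = q_{j-1}(a_j b_j)^2$. The
element $q_j Dz_j$ is the product of $z_j a_j^2$, or of $a_j b_j$, with
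$$\sum_{i<j} (b_j \, \partial_i a_j - a_j \, \partial_i b_j) \, q_{j-1} Dz_i.$$
By induction on~$j$, it follows that $q_j Dz_i$ is a polynomial of degree at most
$4S(j-1)$ for $i \le j$. Finally, we have $Q^2 = (b_0 z_1 \cdots z_m)^2 q_m$.
\end{proof}

We shall use rational $1$-forms $\xi = \sum_i F_i \, dz_i$, and we put
$\xi(D) = \sum_i F_i \, Dz_i$. Taking residues shows that a form
$\sum_p c_p \, dp/p$, with constants~$c_p$ and pairwise non-associate irreducible
polynomials~$p$, is exact only if every~$c_p$ is zero. Part~$(ii)$ below is a
version of Risch's structure theorem~\cite{Ris2}, with the proof of Ax and
Rosenlicht~\cite{Ax, Ros}.

\begin{lemm}
\label{L:Forms}
$(i)$ Every closed $1$-form over~$K_n$ equals
$dU + \sum_s \gamma_s \, dW_s/W_s$ for some $U, W_s$ in~$K_n$ and $\gamma_s$
in~$\CC$.

$(ii)$ Assume $DU + \sum_s \gamma_s W_s^\dagger = 0$ with $U, W_s$ in~$K_n$ and
$\gamma_s$ in~$\CC$. Then there are $c_1, \dots, c_n$ in~$\CC$ satisfying
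$$U + \sum_{i=1}^n c_i \lambda_i = 0 \qquad\text{and}\qquad
\sum_s \gamma_s \frac{dW_s}{W_s} = \sum_{i=2}^n c_i \frac{d\eps_i}{\eps_i}.$$
\end{lemm}

\begin{proof}
$(i)$ Let $\sum_i F_i \, dz_i$ be closed, and view $F_n$ as a function of~$z_n$.
For $i < n$, the function $\partial_i F_n = \partial_n F_i$ has no residues, and
$\partial_i$ commutes with taking residues. So the residues of~$F_n$ lie
in~$\CC$, and partial fractions give
$F_n = \partial_n U + \sum_s \gamma_s \, \partial_n W_s/W_s$. After subtracting
the corresponding form, we have a closed form without~$dz_n$. Such a form is
defined over~$K_{n-1}$, and we use induction.

$(ii)$ The forms $\eta_i = d\eps_i/\eps_i - d\lambda_i$, for $2 \le i \le n$,
vanish on~$D$. They are independent over~$K_n$, since the last differential that
occurs in~$\eta_i$ is~$dz_i$. So they are a basis of the forms over~$K_n$ that
vanish on~$D$, and we can write
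$$dU + \sum_s \gamma_s \, dW_s/W_s = \sum_{i \ge 2} c_i \eta_i$$
with $c_i$ in~$K_n$. By Cartan's formula, the Lie derivative along~$D$ kills
every closed form that vanishes on~$D$. Applying it gives
$\sum_i (Dc_i) \eta_i = 0$, so each $c_i$ lies in~$\CC$. Now
$d(U + \sum_{i \ge 2} c_i \lambda_i)$ is both exact and a constant combination of
forms~$dp/p$, hence it is zero. Both equalities follow, for a suitable~$c_1$.
\end{proof}

\subsection{Places}

A \emph{place of level~$j$} is one of the following valuations of~$K_j$: the
order~$\nu_p$ at a monic irreducible polynomial~$p$ of~$K_{j-1}[z_j]$, or the
valuation $\nu_\infty = -\deg_{z_j}$. If $P_1, P_2$ are nonzero polynomials
in~$\CC[z_1, \dots, z_j]$ of degree at most~$d$, then every place of level~$j$
satisfies
\begin{equation}
\label{E:Ratio}
\vert \nu(P_1/P_2) \vert \le d.
\end{equation}

\begin{defi}
For $j$ exponential, the two places with uniformizer $\pi = z_j^{\pm1}$ are
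called \emph{exponential}. For $j$ primitive, the place $\nu_\infty$, with
uniformizer $\pi = z_j^{-1}$, is called \emph{primitive}. The other
places~$\nu_p$ are called \emph{ordinary}.
\end{defi}

The ring $K_{j-1}[z_j]$ is stable under~$D$. At an ordinary place, $p$ does not
divide~$Dp$. Indeed, comparing leading coefficients would otherwise show that $p$
is a constant, for $j$ primitive, or that $p/z_j^{\deg p}$ is a constant, for $j$
exponential. At a place that is not ordinary, we expand the elements of~$K_j$
in~$K_{j-1}(\!(\pi)\!)$, where $D$ acts termwise. We then write $\overline w$ for
the coefficient of~$\pi^0$ in~$w$, and $\widetilde w$ for its first nonzero
coefficient. At every place we have
\begin{equation}
\label{E:Loss}
\nu(Dw) \ge \nu(w) - 1.
\end{equation}
The next lemma contains the local computations that underlie Risch's algorithm.

\begin{lemm}
\label{L:Local}
Let $\nu$ be a place of level~$j$, and let
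$F = DU + \sum_s \gamma_s W_s^\dagger$ with $U, W_s$ in~$K_j$ and $\gamma_s$
in~$\CC$. Put $\rho = \sum_s \gamma_s \nu(W_s)$, and assume $\nu(F) \ge 0$.

$(i)$ If $\nu$ is ordinary, then $\nu(U) \ge 0$ and $\rho = 0$ hold.

$(ii)$ If $\nu$ is exponential, with $\pi = z_j^{\pm1}$, then $\nu(U) \ge 0$
holds, and we have
$$\overline F = D(\overline U \pm \rho u_j)
+ \sum_s \gamma_s \widetilde W_s^\dagger.$$

$(iii)$ If $\nu$ is primitive, there is $c$ in~$\CC$ with $\nu(U + cz_j) \ge 0$,
and we have
$$\overline F = D(\overline{U + cz_j}) - c \, Dz_j
+ \sum_s \gamma_s \widetilde W_s^\dagger.$$
If moreover $\nu(F) \ge 2$ holds, then $\rho$ is zero.
\end{lemm}

\begin{proof}
$(i)$ A pole of~$U$ would give a pole of~$DU$ of order at least~$2$, whereas each
$W_s^\dagger$ has at most a simple pole. So we have $\nu(U) \ge 0$. Then
$F - \rho p^\dagger$ has no pole, while $p^\dagger$ has one.

$(ii)$ We have $W^\dagger = \widetilde W^\dagger \pm \nu(W) Du_j + O(\pi)$, so
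$DU$ has no pole. For $w$ in~$K_{j-1}^\times$, we have
$D(w\pi^k) = w (w^\dagger \pm k \, Du_j) \pi^k$, which is nonzero for $k \ne 0$
by~\eqref{E:RegExp}. So $U$ has no pole, and the formula follows.

$(iii)$ For $W = \widetilde W \pi^k (1 + w\pi + \cdots)$, we find
$$W^\dagger = \widetilde W^\dagger + (Dw - k \, Dz_j)\pi + O(\pi^2).$$
So again $DU$ has no pole. Write $U = \sum_k U_k \pi^k$. The coefficient
of~$\pi^k$ in~$DU$ is $DU_k - (k-1) U_{k-1} Dz_j$. If $k = \nu(U)$ is negative,
then $U_k$ is a nonzero constant. For $k \le -2$ we would also get
$DU_{k+1} = k U_k Dz_j$, contradicting~\eqref{E:RegPrim}. So $c = -U_{-1}$ is a
constant with $\nu(U + cz_j) \ge 0$, and the formula follows. The coefficient
of~$\pi$ in~$F$ is $D(U_1 + \sum_s \gamma_s w_s) - \rho \, Dz_j$.
By~\eqref{E:RegPrim}, it can vanish only for $\rho = 0$.
\end{proof}

\subsection{The shape of an antiderivative}

Liouville's theorem~\cite{Ros} states that $f$ has an antiderivative in an
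elementary extension of~$K$ if and only if
$f = Dv + \sum_s \gamma_s W_s^\dagger$ holds for some $v, W_s$ in~$K$ and
$\gamma_s$ in~$\CC$. As in~\cite{DaT, Bro2}, one can say which irreducible
polynomials occur. We put
$$q = Q^3 \qquad\text{and}\qquad e = 6mS.$$
By Lemma~\ref{L:Denom}, $q$, $q \, Dz_i$ and $q z_i^\dagger$ are polynomials of
degree at most~$e$.

\begin{prop}
\label{P:Shape}
If $f$ has an elementary antiderivative, then
$f = Dv + \sum_s c_s p_s^\dagger$ holds, where the $p_s$ are the irreducible
factors of~$Q$, the $c_s$ are constants, and the denominator of~$v$ is a product
of powers of the~$p_s$. Moreover, $q \, Dv$ is a polynomial of degree at most~$e$.
\end{prop}

\begin{proof}
Factoring the~$W_s$ gives $f = Dv + \sum_p c_p p^\dagger$, with $p$ ranging over
pairwise non-associate irreducible polynomials. Assume that $p$ does not
divide~$Q$, and let $z_j$ be its last variable. By Lemma~\ref{L:Denom}, the local
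ring of~$p$ in~$K$ is stable under~$D$. As $p$ defines an ordinary place of
level~$j$, we have $\ord_p(p^\dagger) = -1$. Since $f$ has no pole along~$p$, the
argument for Lemma~\ref{L:Local}$(i)$ gives $\ord_p(v) \ge 0$ and $c_p = 0$. For
the last claim, we observe that $qf = a_0 (Q/b_0) Q^2$ and
$q p_s^\dagger = (Q/p_s) \sum_i \partial_i p_s \cdot Q^2 Dz_i$ are polynomials of
degree at most~$e$.
\end{proof}

\section{Cancellation at a place}
\label{S:Cancel}

Differentiating $y z^\alpha$, where $z^\alpha$ is a monomial in the variables
above level~$j$ and $y$ lies in~$K_j$, leads to an expression $Dy + Ay$. A pole
of~$y$ may cancel in this expression. We show here that the order of such a pole
is at most linear in~$\alpha$, with an explicit constant.

\subsection{Iterated expansions}

An \emph{exponent of level~$j$} is a tuple
$\alpha = (\alpha_{j+1}, \dots, \alpha_m)$ of integers. At level~$m$ there is
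only the empty tuple, which we identify with~$0$. We put
$\vert\alpha\vert = \max_i \vert\alpha_i\vert$ and
$z^\alpha = \prod_i z_i^{\alpha_i}$. Exponents are ordered lexicographically:
$\alpha > \alpha'$ means that the last nonzero entry of $\alpha - \alpha'$ is
positive.

Given $w$ in~$K$, we expand it in descending powers of~$z_m$, then expand each
coefficient in descending powers of~$z_{m-1}$, and so on down to~$z_{j+1}$. This
gives
$$w = \sum_\alpha w_\alpha z^\alpha \qquad\text{with $w_\alpha \in K_j$},$$
and embeds $K$ in the field $K_j(\!(z_{j+1}^{-1})\!) \cdots (\!(z_m^{-1})\!)$.
Each~$\partial_i$ acts termwise on these expansions.

\begin{defi}
For $w \ne 0$, we denote by $\ld_j(w)$ the largest exponent~$\alpha$ of level~$j$
with $w_\alpha \ne 0$, and by $\lc_j(w)$ the corresponding coefficient. We put
$\ld_j(0) = -\infty$. We say that $w$ is \emph{$j$-bounded} if $\ld_j(w) \le 0$
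holds, and we then write $\ct_j(w)$ for its coefficient of exponent~$0$. For an
exponent $\alpha$ of level~$j$, we put
$$\phi_\alpha = (z^\alpha)^\dagger = \sum_{i>j} \alpha_i z_i^\dagger.$$
\end{defi}

The map $\lc_j$ is multiplicative. An element~$w$ is $(j-1)$-bounded if and only
if it is $j$-bounded and $\ct_j(w)$ has no pole at $z_j = \infty$.

\begin{exam}
\label{X:Gamma}
Let $z_2 = e^x$ and $z_3 = \exp(Nx + z_2)$, with $N$ a positive integer. Then
$$\int z_2 z_3 \, dx = z_3 \sum_{k=0}^N (-1)^k \frac{N!}{(N-k)!} \, z_2^{-k},$$
although all degrees in the data are at most~$1$. At level~$2$ and for
$\alpha = (1)$, we have $\phi_\alpha = N + z_2$. For $y = z_2^{-N}(1 - z_2)$, the
sum $y^\dagger + \phi_\alpha$ vanishes to order~$2$ at $z_2 = 0$. This
cancellation is what allows a pole of order~$N$.
\end{exam}

\subsection{Constant terms}

We first show that the constant term of~$\phi_\alpha$ has the form considered in
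Lemma~\ref{L:Local}, with controlled coefficients. Put $b = b_2 \cdots b_m$. For
each~$i$, the product $b\lambda_i$ is a polynomial whose coefficients are
Gaussian integers of absolute value at most~$S^m$. Also, each $\lc_j(\eps_i)$ is
a quotient of polynomials of degree at most~$S$.

\begin{lemm}
\label{L:Constant}
Let $\alpha$ be an exponent of level $j \ge 1$ such that $\phi_\alpha$ is
$j$-bounded. Then there are $c_{j+1}, \dots, c_m$ in~$\CC$, with
$\sum_i \vert c_i \vert \le S^{m^2} \vert\alpha\vert$, such that
$V_j = \sum_{i>j} c_i \lambda_i$ is $j$-bounded and we have
\begin{equation}
\label{E:Constant}
\ct_j(\phi_\alpha) = D(\ct_j V_j) - \sum_{i>j} c_i \lc_j(\eps_i)^\dagger.
\end{equation}
\end{lemm}

\begin{proof}
For $k = m, \dots, j$ in turn, we arrange that $V_k = \sum_{i>k} c_i \lambda_i$
is $k$-bounded and satisfies
\begin{equation}
\label{E:Step}
\ct_k(\phi_\alpha) = D(\ct_k V_k) - \sum_{i>k} c_i \lc_k(\eps_i)^\dagger
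+ \sum_{j < i \le k} \alpha_i z_i^\dagger.
\end{equation}
For $k = m$, this is the definition of~$\phi_\alpha$. Assume it for some $k > j$,
and put $\sigma_k = \vert\alpha\vert + \sum_{i>k} \vert c_i \vert$. The left side
of~\eqref{E:Step} has no pole at $z_k = \infty$, so Lemma~\ref{L:Local} applies
at that place, with $U = \ct_k V_k$.

If $k$ is exponential, we put $c_k = -\rho$. As $\lambda_k = u_k$ and
$\lc_{k-1}(\eps_k) = 1$ hold, Lemma~\ref{L:Local}$(ii)$ gives the required
properties for~$k-1$. By~\eqref{E:Ratio}, we have
$\vert c_k \vert \le S \sigma_k$.

If $k$ is logarithmic, we let $c_k$ be the constant~$c$ of
Lemma~\ref{L:Local}$(iii)$. As $\lambda_k = z_k$ and
$Dz_k = \lc_{k-1}(\eps_k)^\dagger$ hold, the required properties for~$k-1$ follow
again. If $c_k$ is not zero, the leading term of~$U$ at $z_k = \infty$ is
$-c_k z_k$, whence
$$-c_k = \lc_0(V_k) = \lc_0(bV_k)/\lc_0(b).$$
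The denominator is a nonzero Gaussian integer, and the numerator is a coefficient
of the polynomial $\sum_{i>k} c_i \, b\lambda_i$. So we have
$\vert c_k \vert \le S^m \sigma_k$.

In both cases we get $\sigma_{k-1} \le S^{m+1} \sigma_k$. There are at most
$m-1$~steps, and $\sigma_m$ equals~$\vert\alpha\vert$.
\end{proof}

\subsection{A linear bound}

We put $R = S^{5m^2}$, and note that $R \ge e + 2$ holds.

\begin{prop}
\label{P:Cancel}
Let $\alpha$ be an exponent of level $j \ge 1$ such that $\phi_\alpha$ is
$j$-bounded, let $\nu$ be a place of level~$j$, and let $y$ belong
to~$K_j^\times$. Then
$$\nu\big(y^\dagger + \ct_j(\phi_\alpha)\big) \ge 2
\qquad\text{implies}\qquad \vert\nu(y)\vert \le R \, \vert\alpha\vert.$$
\end{prop}

\begin{proof}
Take $c_{j+1}, \dots, c_m$ as in Lemma~\ref{L:Constant}. Put $U = \ct_j V_j$, and
put $W_i = \lc_j(\eps_i)$ for every $i \ge 2$, so that $W_i = \eps_i$ holds for
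$i \le j$. By~\eqref{E:Constant}, Lemma~\ref{L:Local} applies to
$$F = y^\dagger + \ct_j(\phi_\alpha)
= DU + y^\dagger - \sum_{i>j} c_i W_i^\dagger,
\qquad\text{with}\qquad \rho = \nu(y) - \sum_{i>j} c_i \nu(W_i).$$
If $\nu$ is ordinary or primitive, we obtain $\rho = 0$, and \eqref{E:Ratio}
gives $\vert\nu(y)\vert \le S^{m^2+1} \vert\alpha\vert$.

Assume now that $\nu$ is exponential, with $\pi = z_j^{\pm1}$. We shall
read~$\nu(y)$ from a linear system in $2m$ real unknowns. Put $c_j = \pm\rho$.
Since $\overline F$ is zero, Lemma~\ref{L:Local}$(ii)$ gives $\nu(U) \ge 0$ and
$$D(\overline U + c_j \lambda_j) + \widetilde y^\dagger
- \sum_{i>j} c_i \widetilde W_i^\dagger = 0.$$
This is an equality in~$K_{j-1}$. Lemma~\ref{L:Forms}$(ii)$ provides
$c_1, \dots, c_{j-1}$ satisfying
\begin{equation}
\label{E:Relations}
\overline U + \sum_{i=1}^j c_i \lambda_i = 0 \qquad\text{and}\qquad
\frac{d\widetilde y}{\widetilde y}
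= \sum_{i=2}^m c_i \frac{d\widetilde W_i}{\widetilde W_i},
\end{equation}
where we used $\widetilde W_j = 1$. As we have $\nu(W_j) = \pm1$ and
$\nu(W_i) = 0$ for $i < j$, the definition of~$c_j$ reads
\begin{equation}
\label{E:Order}
\nu(y) = \sum_{i=2}^m c_i \nu(W_i).
\end{equation}
Write $\widehat w$ for the leading term $\widetilde w \, \pi^{\nu(w)}$. We claim
that $c = (c_1, \dots, c_m)$ satisfies the following two conditions:
\begin{itemize}
\item[(a)] the element $V = \sum_{i=1}^m c_i \lambda_i$ is $j$-bounded, and
$\nu(\ct_j V) > 0$ holds;
\item[(b)] $\sum_{i=2}^m \Im(c_i) \ord_p(\widehat W_i) = 0$ holds for each
irreducible~$p$ in $\CC[z_1, \dots, z_j]$.
\end{itemize}
Indeed, (a) follows from $\nu(U) \ge 0$ and the first equality
in~\eqref{E:Relations}. The second equality and~\eqref{E:Order} give
$d\widehat y/\widehat y = \sum_i c_i \, d\widehat W_i/\widehat W_i$. So
$\sum_i c_i \ord_p(\widehat W_i)$ is the integer $\ord_p(\widehat y)$, which
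proves~(b).

We now view (a) and~(b) as conditions on an arbitrary vector~$c$ of~$\CC^m$. Let
$\delta = \ld_j(b)$. Condition~(a) says that $(bV)_\gamma$ vanishes for
$\gamma > \delta$, and that $(bV)_\delta$ contains no power~$z_j^n$ with
$\nu(z_j^n) \le \nu(b_\delta)$. So it requires the vanishing of a fixed set of
coefficients of the polynomial $\sum_i c_i \, b\lambda_i$. In~(b), each
$\widehat W_i$ is a quotient of polynomials of degree at most~$S$. Hence (a)
and~(b) form a homogeneous linear system in the $2m$ unknowns
$\Re c_i, \Im c_i$, with integer coefficients of absolute value at most~$S^m$.
The same bound holds for the coefficients of the linear form
$$\kappa(c) = \sum_{i=2}^m \Re(c_i) \, \nu(W_i).$$

Next we show that $\kappa$ vanishes on those solutions of the system that have
$c_i = 0$ for $i > j$. These solutions form a real vector space defined
over~$\QQ$, so we may assume that all $\Re c_i$ and $\Im c_i$ are integers. As
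$j$ is exponential, $V$ then lies in~$K_{j-1}$, and (a) forces $V = 0$.
Differentiating gives $\sum_{i=2}^j c_i \eps_i^\dagger = 0$. We have
$\widehat W_i = \eps_i$ for $i \le j$, so (b) gives
$\sum_{i=2}^j \Im(c_i) \, \eps_i^\dagger = 0$. Therefore
$\prod_{i=2}^j \eps_i^{\Re c_i}$ is a constant. But $\eps_j$ is~$z_j$, and the
other factors lie in~$K_{j-1}$. So $\Re c_j$ is zero, and so is
$\kappa(c) = \pm\Re c_j$.

Consequently, $\kappa$ is a linear combination of the equations of the system and
of the coordinate forms $\Re c_i, \Im c_i$ with $i > j$. We may use an
independent family of these forms, which has at most $2m$ members. By Cramer's
rule, the coefficients of the combination then have absolute value at most
$(2m)! \, S^{2m^2}$. We evaluate at the vector~$c$ constructed above, for which
$\kappa(c) = \nu(y)$ holds by~\eqref{E:Order}. This gives
$$\vert\nu(y)\vert \le 2 \, (2m)! \, S^{2m^2} \sum_{i>j} \vert c_i \vert
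\le 2 \, (2m)! \, S^{3m^2} \vert\alpha\vert.$$
The result follows from $2 \, (2m)! \le 2^{2m^2} \le S^{2m^2}$.
\end{proof}

\section{The degree bound}
\label{S:Degree}

Throughout this section, $v$ is an element of~$K$ such that $q \, Dv$ is a
polynomial~$G$ of degree at most~$e$. We bound the poles of all
coefficients~$v_\alpha$, at all levels, and then deduce Theorem~A.

\subsection{A triangular system}

Fix a level $j \ge 1$. The operator $qD$ is a combination of the~$\partial_i$
with polynomial coefficients, so it can be applied termwise:
\begin{equation}
\label{E:Termwise}
G = \sum_\alpha (q \, Dv_\alpha + q\phi_\alpha v_\alpha) \, z^\alpha.
\end{equation}
Here $q$ and every $q\phi_\alpha$ are polynomials of degree at most~$e$. We
extract from~\eqref{E:Termwise} one equation for each~$v_\alpha$. The inequality
that makes this possible, \eqref{E:Monotone} below, is a version of a basic
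property of Rosenlicht's differential valuations~\cite{Ros2}.

\begin{lemm}
\label{L:Triangular}
For each exponent $\alpha$ of level~$j$, there is an element
\begin{equation}
\label{E:Right}
r = g + \sum_{\alpha' > \alpha, \ \vert\alpha' - \alpha\vert \le e}
(s_{\alpha'} Dv_{\alpha'} + t_{\alpha'} v_{\alpha'}),
\end{equation}
where $g, s_{\alpha'}, t_{\alpha'}$ are quotients of polynomials in
$\CC[z_1, \dots, z_j]$ of degree at most~$e$, such that

$(i)$ if $\phi_\alpha$ is not $j$-bounded, we have $v_\alpha = r$;

$(ii)$ if $\phi_\alpha$ is $j$-bounded, we have
$Dv_\alpha + \ct_j(\phi_\alpha) \, v_\alpha = r$.
\end{lemm}

\begin{proof}
Put $\psi(\alpha) = \max(0, \ld_j \phi_\alpha)$. We first prove that
\begin{equation}
\label{E:Monotone}
\alpha' < \alpha \qquad\text{implies}\qquad
\alpha' + \psi(\alpha') < \alpha + \psi(\alpha).
\end{equation}
Let $\gamma = \alpha - \alpha'$, and let $\gamma_i > 0$ be its last nonzero
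entry. Then $\phi_\gamma$ lies in $K_{i-1} + z_i^{-1} K_{i-1}$, which gives
$\psi(\gamma) < \gamma$. From $\phi_{\alpha'} = \phi_\alpha - \phi_\gamma$ we get
$\psi(\alpha') \le \psi(\alpha) + \psi(\gamma) < \psi(\alpha) + \gamma$, as
required.

Now let $\beta = \ld_j(q) + \psi(\alpha)$. This is the largest exponent that
occurs in~$q$ or in~$q\phi_\alpha$, so its entries lie between $0$ and~$e$. We
compare the coefficients of~$z^{\alpha+\beta}$ in~\eqref{E:Termwise}.
By~\eqref{E:Monotone}, the terms of index $\alpha' < \alpha$ do not contribute.
We find
\begin{multline*}
q_\beta \, Dv_\alpha + (q\phi_\alpha)_\beta \, v_\alpha \\
= G_{\alpha+\beta} - \sum_{\alpha' > \alpha}
\big(q_{\alpha+\beta-\alpha'} \, Dv_{\alpha'}
+ (q\phi_{\alpha'})_{\alpha+\beta-\alpha'} \, v_{\alpha'}\big).
\end{multline*}
A term of the sum can be nonzero only if the entries of $\alpha+\beta-\alpha'$
lie between $0$ and~$e$, which implies $\vert\alpha' - \alpha\vert \le e$. In
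case~$(i)$, we have $q_\beta = 0$ and $(q\phi_\alpha)_\beta \ne 0$, and we divide
by $(q\phi_\alpha)_\beta$. In case~$(ii)$, we have $q_\beta \ne 0$ and
$(q\phi_\alpha)_\beta = q_\beta \ct_j(\phi_\alpha)$, and we divide by~$q_\beta$.
\end{proof}

\subsection{The rank of an exponent}

By Lemma~\ref{L:Triangular}, each coefficient depends only on nearby coefficients
with larger exponents. For steps of bounded length, the lexicographic order can
be replaced by a numerical weight, in the usual way, by reading exponents in a
large base.

\begin{defi}
The \emph{rank} of an exponent $\alpha$ of level~$j$ is the integer
$$h(\alpha) = (2R)^{m-j} - \sum_{i>j} (2R)^{i-j-1} \alpha_i.$$
Thus the empty exponent has rank~$1$, and we have $h(k, \alpha) = 2R \, h(\alpha) - k$.
The \emph{admissible} exponents are defined inductively: the empty exponent is
admissible, and $(k, \alpha)$ is admissible if $\alpha$ is admissible and
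$k \le R \, h(\alpha)$ holds.
\end{defi}

\begin{lemm}
\label{L:Rank}
$(i)$ If $\alpha$ is admissible, we have
$h(\alpha) \ge \max(1, \vert\alpha\vert)$.

$(ii)$ If $\alpha' > \alpha$ and $\vert\alpha' - \alpha\vert \le e$ hold, we have
$h(\alpha') \le h(\alpha) - 1$.
\end{lemm}

\begin{proof}
$(i)$ If $h(\alpha) \ge 1$ and $k \le R \, h(\alpha)$ hold, then
$2R \, h(\alpha) - k$ is at least $h(\alpha)$ and at least~$\vert k \vert$. We
conclude by induction.

$(ii)$ Since $e \le 2R - 1$ holds, we have
$(2R)^n - e \sum_{l<n} (2R)^l \ge 1$ for every $n \ge 0$.
\end{proof}

The main estimate follows. The constant~$R$ in it is the same at every level, and
this is why the final bound is only singly exponential.

\begin{prop}
\label{P:Poles}
Let $\alpha$ be an exponent of level $j \ge 1$ with $v_\alpha \ne 0$. Then
$\alpha$ is admissible, and every place~$\nu$ of level~$j$ satisfies
\begin{equation}
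\label{E:Poles}
\nu(v_\alpha) \ge -R \, h(\alpha).
\end{equation}
\end{prop}

\begin{proof}
We use descending induction on~$j$. Admissibility is clear for $j = m$. For
$j < m$, it follows from the result at level~$j+1$, applied to the
place~$\nu_\infty$. By Lemma~\ref{L:Rank}$(i)$, all exponents~$\alpha$ of
level~$j$ with $v_\alpha \ne 0$ therefore have positive rank. So we can
prove~\eqref{E:Poles} by induction on~$h(\alpha)$.

Let $r$ be as in Lemma~\ref{L:Triangular}. By Lemma~\ref{L:Rank}$(ii)$ and the
induction hypothesis, each $v_{\alpha'}$ that occurs in~\eqref{E:Right} satisfies
$\nu(v_{\alpha'}) \ge -R(h(\alpha) - 1)$. Using \eqref{E:Ratio}, \eqref{E:Loss}
and $R \ge e + 2$, we obtain
$$\nu(r) \ge -R(h(\alpha) - 1) - e - 1 \ge -R \, h(\alpha) + 1.$$
If $\phi_\alpha$ is not $j$-bounded, we have $v_\alpha = r$, and we are done.
Otherwise, assume that \eqref{E:Poles} fails. Then we find
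$$\nu\big(v_\alpha^\dagger + \ct_j(\phi_\alpha)\big)
= \nu(r) - \nu(v_\alpha) \ge 2.$$
Proposition~\ref{P:Cancel} and Lemma~\ref{L:Rank}$(i)$ give
$\vert\nu(v_\alpha)\vert \le R \, \vert\alpha\vert \le R \, h(\alpha)$, a
contradiction.
\end{proof}

\subsection{From coefficients to degrees}

The numerator of~$v$ is determined by its denominator and by finitely many
coefficients of its expansion. We use this to bound the degrees one variable at a
time.

\begin{proof}[Proof of Theorem~A]
Let $v$ be as in Proposition~\ref{P:Shape}. We may assume $v \ne 0$. Write
$v = P/T$ with coprime polynomials $P, T$, and let $B_i$ be the larger of their
degrees in~$z_i$. Define $H_m = 1$ and $H_{j-1} = 2R H_j + B_j$. Then
$h(\alpha) \le H_j$ holds for every exponent~$\alpha$ of level~$j$ that satisfies
$\vert\alpha_i\vert \le B_i$ for all~$i$.

Let $\nu$ be a place of level~$j$. For each exponent~$\gamma$ of level~$j$ that
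occurs in~$P$, we have $P_\gamma = \sum_\delta T_\delta \, v_{\gamma-\delta}$,
and $T_\delta \ne 0$ implies $\vert\gamma_i - \delta_i\vert \le B_i$ for all~$i$.
Proposition~\ref{P:Poles} yields
\begin{equation}
\label{E:Gauss}
\min_\gamma \nu(P_\gamma) \ge \min_\delta \nu(T_\delta) - R H_j.
\end{equation}
For $\nu = \nu_\infty$, this says $\deg_{z_j} P \le \deg_{z_j} T + R H_j$. Next,
let $p$ be an irreducible factor of~$T$ with last variable~$z_j$, and let $\nu$
be the place it defines. As $p$ does not divide~$P$, the left side
of~\eqref{E:Gauss} is zero, and we get $\ord_p(T) \le R H_j$.

An irreducible factor of~$T$ that involves~$z_j$ has last variable~$z_i$ for some
$i \ge j$. Its multiplicity is thus at most $R H_i \le R H_j$. All these factors
divide~$Q$, so we have $\deg_{z_j} T \le 2mS \cdot R H_j$. This gives
$B_j \le (2mS + 1) R H_j$, whence
$$H_{j-1} \le (2mS + 3) R H_j \le S^{3m^2} R H_j = S^{8m^2} H_j.$$
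We conclude that $B_j \le H_{j-1} \le H_0 \le S^{8m^3}$ holds for every~$j$.
\end{proof}

\section{Complexity results and lower bounds}
\label{S:Complexity}

We now specify the input format of Theorem~B. A \emph{formula} is an expression
built with $+, -, \times, /$ from Gaussian integers and powers~$z_i^k$, where all
numbers are written in binary and no division by zero occurs. An input consists
of the type of each index and of formulas for $u_2, \dots, u_m$ and~$f$. As
in~\cite{Ris}, the tower is assumed to be regular.

\subsection{Reduction to linear algebra}

Theorem~A involves the factors of~$Q$ over~$\CC$. To avoid computing them, we
take as unknown the differential of the antiderivative. Put $B = S^{8m^3}$.

\begin{prop}
\label{P:System}
The function $f$ has an elementary antiderivative if and only if there are
polynomials $X_1, \dots, X_m$ of degree at most~$eB$ that satisfy
\begin{gather}
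\label{E:Closed}
Q (\partial_k X_i - \partial_i X_k)
= (B+1)(X_i \, \partial_k Q - X_k \, \partial_i Q)
\qquad\text{for $i < k$},\\
\label{E:Value}
\sum_i X_i \cdot Q^2 Dz_i = Q^{B+3} f.
\end{gather}
\end{prop}

\begin{proof}
Put $\xi = Q^{-B-1} \sum_i X_i \, dz_i$. Then \eqref{E:Closed} says that $\xi$ is
closed, and \eqref{E:Value} says $\xi(D) = f$. If both hold,
Lemma~\ref{L:Forms}$(i)$ provides an elementary antiderivative. Conversely, with
the notation of Theorem~A, take $\xi = d(P/T) + \sum_s c_s \, dp_s/p_s$. As $T$
divides~$Q^B$, the coefficients of $Q^{B+1} \xi$ are polynomials. Their degree is
at most $B + 2mS(B+1) \le eB$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Equations \eqref{E:Closed} and~\eqref{E:Value} form a linear system in the
$m(eB+1)^m$ coefficients of the~$X_i$. Its entries are Gaussian integers, and its
total bit size is~$S^{O(m^4)}$. After separating real and imaginary parts, its
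solvability amounts to the equality of the ranks of two integer matrices. Building
the system and computing these ranks takes time~$S^{O(m^4)}$.

Consider now an input of length~$n$ given by formulas. We obtain $a_j$ and~$b_j$
by the usual rules for fractions, without simplifying. Under these rules the
degrees at most add. The sum of the absolute values of all coefficients of the
numerator and the denominator is submultiplicative. So we can take
$S = 2^{O(n)}$, and we have $m \le n$. The system is obtained from the input by
$n^{O(1)}$ additions, multiplications and partial differentiations of
polynomials: we use the recursion in the proof of Lemma~\ref{L:Denom}
for~$Q^2 Dz_i$, and repeated squaring for the power of~$Q$. All intermediate
results, written densely, have length~$2^{n^{O(1)}}$. By the facts recalled in the
Appendix, this chain of operations and the two rank computations can be carried
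out in space~$n^{O(1)}$.
\end{proof}

\begin{rema}
Regularity can be tested within the same bounds. By Risch's structure
theorem~\cite{Ris2}, it is equivalent to the linear independence of
$D\lambda_2, \dots, D\lambda_m$ over~$\QQ$, which is again a rank condition.
\end{rema}

\subsection{Lower bounds}

In Example~\ref{X:Gamma}, a coefficient of the data becomes a degree in the
antiderivative. Alternating logarithms and exponentials makes such coefficients
multiply. The hardness proof encodes a subset sum in a coefficient of a product
of binomials, an idea that goes back to D.\,Plaisted~\cite{Pla}.

\begin{proof}[Proof of Proposition~C]
$(i)$ Put $N = \lfloor (S-1)/2 \rfloor$, $s_0 = 0$ and $E_0 = 1$. For
$1 \le k \le n$, put $s_k = -x^{n+1-k}$, and define real functions of $x > 0$ by
$$L_k = \log\big((x+k-1) E_{k-1}\big), \qquad
E_k = \exp\big(N(L_k - s_{k-1}) + s_k\big).$$
By induction we have $E_k = W_k \exp(s_k)$, with $W_0 = 1$ and
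$W_k = ((x+k-1) W_{k-1})^N$. So $x, L_1, E_1, \dots, L_n, E_n$ generate the same
field as the algebraically independent functions
$x, \log x, \dots, \log(x+n-1), \exp(s_1), \dots, \exp(s_n)$. They therefore form
a regular tower of height~$m$. With $f = E_n = W_n \exp(-x)$, the size is at most
$\max(n, 2N+1) \le S$. An antiderivative of~$f$ is
$$v = -\frac{W_n + W_n' + W_n'' + \cdots}{W_n} \, E_n.$$
The polynomial $W_n$ has nonnegative coefficients and is divisible by~$x^{N^n}$.
The numerator is thus positive at~$0$, and the denominator of~$v$ is divisible
by~$x^{N^n}$. By Lemma~\ref{L:Forms}$(ii)$, in any antiderivative of the form
$P/T + \sum_s c_s \log p_s$, the part~$P/T$ differs from~$v$ by a linear
combination of the~$\lambda_i$. Here the $\lambda_i$ are polynomials, so
$x^{N^n}$ divides~$T$.

$(ii)$ Let $z_2 = \log(1+x)$. For an integer $k \ne -1$, integration by parts
shows that $x^k z_2$ has an elementary antiderivative. For $k = -1$ it has none,
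as the dilogarithm is not elementary. Given positive integers
$t, t_1, \dots, t_n$, the function
$$f = z_2 \, (1 + x^{t_1}) \cdots (1 + x^{t_n}) / x^{t+1}$$
therefore has an elementary antiderivative if and only if no subfamily of
$t_1, \dots, t_n$ has sum~$t$. This is the complement of the subset sum problem.
\end{proof}

\section{Extension to other towers}
\label{S:Extension}

\subsection{Special functions}

Define an \emph{extended tower} to be a tower followed by further indices~$j$
with $Dz_j = u_j$, where $u_j = a_j/b_j$ is an arbitrary nonzero element
of~$K_{j-1}$. Regularity, size and~$Q$ are defined as before. This allows error
functions, exponential integrals, polylogarithms and other iterated integrals,
provided that they are adjoined after all the exponentials.

\begin{prop}
Theorems~A and~B hold for regular extended towers, where an antiderivative is
called elementary if it lies in an elementary extension of~$K$.
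\end{prop}

\begin{proof}
We count the new indices as primitive, and put $\lambda_j = 0$ and $\eps_j = 1$
for them. Lemma~\ref{L:Denom} remains true because
$q_j Dz_j = q_{j-1} a_j^3 b_j$ holds. In the proof of Lemma~\ref{L:Constant}, the
new indices~$k$ are treated first, while $V_k$ is still zero. So
Lemma~\ref{L:Local}$(iii)$ gives \eqref{E:Step} for~$k-1$ with $c_k = 0$. In the
proof of Proposition~\ref{P:Cancel}, Lemma~\ref{L:Forms}$(ii)$ is applied only
below an exponential index, hence inside the original tower. The other arguments
use nothing about a primitive index except $Dz_j \in K_{j-1}$ and regularity.
\end{proof}

\subsection{Arbitrary constants}

The hypothesis on the coefficients enters the proof of Theorem~A only through the
value of~$R$ in Proposition~\ref{P:Cancel}. Some value works for every regular
tower over~$\CC$. Indeed, fix a place~$\nu$ of level~$j$. The pairs
$(\nu(y), \alpha)$ that satisfy the hypothesis of the proposition form a subgroup
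of $\ZZ \times \ZZ^{m-j}$. By Lemma~\ref{L:Local} and~\eqref{E:RegExp}, this
subgroup meets $\ZZ \times \{0\}$ trivially, so $\nu(y)$ is a linear function
of~$\alpha$ on it. That function is zero at each ordinary place where no
$\ct_j(\phi_\alpha)$ has a pole, which leaves finitely many places. Let $R_0$ be
the resulting constant, which depends only on the tower. Then Theorem~A holds for
arbitrary complex coefficients with the bound
$$\big((2mS+3) \max(R_0, 6mS+2)\big)^m,$$
where $S$ now bounds only the degrees of the data.

\subsection{Further questions}

Theorem~A and Proposition~C place the optimal exponent of~$S$ between $(m-1)/2$
and~$8m^3$ for odd~$m$. The factor $m^2$ that separates them comes from the value
of~$R$, and we do not know whether it is needed. Likewise, the exact complexity
of the decision problem is left open between $\coNP$ and~$\PSPACE$.

Algebraic extensions are not covered here. The expansions of
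Section~\ref{S:Cancel} would become Puiseux expansions, and
Lemma~\ref{L:Forms}$(i)$ would have to be replaced by a test for the torsion of
divisors.

Finally, one may ask about general Liouvillian towers, in which arbitrary
primitives occur inside exponentials. The constant term of~$\phi_\alpha$ then need
not have the form~\eqref{E:Constant}, and the order of cancellation at a
primitive place is determined by an integration problem one level down. We do not
know whether a singly exponential bound still holds in that case.

\section*{Appendix: Basic facts from complexity theory}

The space used by an algorithm is the length of its work tape. The read-only
input and the write-only output are not counted. The class $\PSPACE$ consists of
the problems that can be decided in polynomial space. Two standard facts are used
in Section~\ref{S:Complexity}.

First, the following can be computed in space polylogarithmic in the length of
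the input and the output: sums, products and derivatives of densely written
polynomials with integer or Gaussian integer coefficients, and the rank of an
integer matrix~$M$. The rank is read from the characteristic polynomial
of~$M^{\mathsf T} M$~\cite{IMR}. All these operations have uniform Boolean
circuits of polylogarithmic depth~\cite{BCP}, and such circuits can be evaluated
in polylogarithmic space~\cite{Bor}.

Second, consider a chain of $t$ computations, each of which reads the input and
the outputs of the earlier ones. Assume that each uses space at most~$s$ and that
all inputs and outputs have length at most~$2^s$. Then the whole chain can be run
in space polynomial in $t$ and~$s$. No intermediate result is stored, and each of
its bits is recomputed when it is needed.

\begin{thebibliography}{99}

\bibitem{Ax} J.\,Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971)
252--268.

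\bibitem{Bla1} S.\,Blake, \emph{Parallel integration over simple radical
extensions}, arXiv:2608.29482.

\bibitem{Bla2} S.\,Blake, \emph{Parallel integration over simple radical
extensions II: mixed towers}, arXiv:2609.13643.

\bibitem{Bla3} S.\,Blake, \emph{Parallel integration over simple radical
extensions III: antiderivatives in terms of special functions}, arXiv:2610.04477.

\bibitem{Bor} A.\,Borodin, \emph{On relating time and space to size and depth},
SIAM J. Comput. 6 (1977) 733--744.

\bibitem{BCP} A.\,Borodin, S.\,Cook \& N.\,Pippenger, \emph{Parallel computation
for well-endowed rings and space-bounded probabilistic machines}, Inform. and
Control 58 (1983) 113--136.

\bibitem{Bro} M.\,Bronstein, \emph{Symbolic Integration I: Transcendental
Functions}, second edition, Springer (2005).

\bibitem{Bro2} M.\,Bronstein, \emph{Structure theorems for parallel integration},
J. Symbolic Comput. 42 (2007) 757--769.

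\bibitem{CDG} S.\,Chen, H.\,Du, Y.\,Gao, H.\,Huang, W.\,Li \& Z.\,Li,
\emph{Complete reduction for derivatives in a transcendental Liouvillian
extension}, arXiv:2602.03592.

\bibitem{Dav} J.\,H.\,Davenport, \emph{The parallel Risch algorithm (I)}, Proc.
EUROCAM~'82, Lecture Notes in Comput. Sci. 144, Springer (1982).

\bibitem{DaT} J.\,H.\,Davenport \& B.\,M.\,Trager, \emph{On the parallel Risch
algorithm (II)}, ACM Trans. Math. Software 11 (1985) 356--362.

\bibitem{DuR} H.\,Du \& C.\,G.\,Raab, \emph{Reduction systems and degree bounds
for integration}, J. Symbolic Comput. (2025).

\bibitem{IMR} O.\,Ibarra, S.\,Moran \& L.\,Rosier, \emph{A note on the parallel
complexity of computing the rank of order $n$ matrices}, Inform. Process. Lett.
11 (1980) 162.

\bibitem{Kal} E.\,Kaltofen, \emph{A note on the Risch differential equation},
Proc. EUROSAM~84, Lecture Notes in Comput. Sci. 174, Springer (1984) 359--366.

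\bibitem{NoM} A.\,C.\,Norman \& P.\,M.\,A.\,Moore, \emph{Implementing the new
Risch integration algorithm}, Proc. 4th Internat. Colloquium on Advanced
Computing Methods in Theoretical Physics (1977) 99--110.

\bibitem{Pla} D.\,A.\,Plaisted, \emph{Some polynomial and integer divisibility
problems are NP-hard}, SIAM J. Comput. 7 (1978) 458--464.

\bibitem{Ris} R.\,H.\,Risch, \emph{The problem of integration in finite terms},
Trans. Amer. Math. Soc. 139 (1969) 167--189.

\bibitem{Ris2} R.\,H.\,Risch, \emph{Algebraic properties of the elementary
functions of analysis}, Amer. J. Math. 101 (1979) 743--759.

\bibitem{Ros} M.\,Rosenlicht, \emph{On Liouville's theory of elementary
functions}, Pacific J. Math. 65 (1976) 485--492.

\bibitem{Ros2} M.\,Rosenlicht, \emph{Differential valuations}, Pacific J. Math.
86 (1980) 301--319.

\end{thebibliography}

\end{document}
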